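\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\partial}
\newcommand{\tb}{\bar\theta}
\newcommand{\act}{\mathcal{A}}
\newcommand{\lin}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

\title[Bulk two-point connectivity of the wired UST]
{The bulk two-point connectivity of the wired uniform spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The branches of a wired uniform spanning tree started from two interior
points of a planar domain either merge or reach the boundary separately. The
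second event has the same probability as the event that a random walk avoids
an independent loop-erased random walk. We compute the scaling limit of this
probability, as an explicit convergent series in the hyperbolic distance
between the points. We also prove that the limit satisfies no linear
differential equation with polynomial coefficients, so that it has no formula
of the type known for boundary points. The proof rests on a Pfaffian
companion to Fomin's identity, valid for any two vertices of any planar
network.
\end{abstract}

\maketitle

\section{Introduction}

Run a simple random walk until it leaves a planar domain and erase its loops
in the order in which they appear. The result is loop-erased random walk
(LERW). Much of the theory of LERW is about one quantity, the probability that
a second, independent walk leaves the domain without touching the erased path.
By Wilson's algorithm \cite{Wil}, this is the probability that the two
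starting points lie in different components of the wired uniform spanning tree
(UST) once the wired boundary is removed. For starting points on the boundary,
probabilities of this kind are computed by Fomin's identity \cite{Fom}. For
starting points in the interior, the scaling limit is known to be conformally
invariant \cite{LSW}, and the exponent at short distances is known to be $3/4$
\cite{Ken1,Mas}. To our knowledge the limit itself has not been determined. In
this paper we determine it.

Let $D$ be a Jordan domain and let $z,w\in D$ be distinct. Let $S^1,S^2$ be
independent simple random walks on $z+\delta\Z^2$, started at $z$ and at a
vertex closest to $w$, and stopped when their linear interpolations reach
$\p D$. Writing $LE$ for loop erasure, set
\[
 P_\delta=\Prob\{LE(S^1)\text{ and }S^2\text{ have no common vertex in }D\}.
\]
Let $d$ be the hyperbolic distance from $z$ to $w$ in $D$. It is normalized so
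that $0$ and $r$ are at distance $\log\frac{1+r}{1-r}$ in the unit disk. We
write $k=e^{-d}$.

The answer is a sum over pairs $(M,N)$, where $M$ is a finite set of positive
odd integers and $N$ is a finite set of positive even integers. Either set may
be empty. We write $|M|$ for the cardinality of $M$, $\Sigma M$ for the sum of
its elements, and $\Pi M$ for their product. Let
\begin{gather*}
 C(M,N)=\frac{\prod_{m<m'\in M}(m'-m)\,\prod_{n<n'\in N}(n'-n)}
             {\prod_{m\in M,\,n\in N}(m+n)},\\
 T(M,N)=\Big(\frac4{\pi^2}\Big)^{|M|}C(M,N)^2\,k^{\Sigma M+\Sigma N},
\end{gather*}
and, with $h_j=1-\frac12+\dots+\frac{(-1)^{j-1}}j$,
\begin{multline*}
 \Lambda(M,N)=\Big(|M|+|N|+\frac12\Big)(d-2\log2)+1\\
 +\sum_{j\in M\cup N}\Big(\frac1j+2h_j\Big)
 +\sum_{m\in M,\,n\in N}\frac4{m+n}.
\end{multline*}

\begin{theorem}\label{thm:main}
As $\delta\to0$, the probability $P_\delta$ converges to
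\begin{equation}\label{eq:main}
 P=\sum_{|M|=|N|}\frac{\Pi M}{\Pi N}\,T(M,N)
   -\sum_{|M|=|N|+1}\frac{\Pi N}{\Pi M}\,T(M,N)\,\Lambda(M,N).
\end{equation}
Both series converge absolutely for every $d>0$.
\end{theorem}

Equivalently, $P$ is the probability that a Brownian motion from $w$ exits $D$
without hitting an independent radial SLE$_2$ curve aimed at $z$, whose
starting point is sampled from harmonic measure at $z$. The first terms of
\eqref{eq:main} show that the two branches merge with probability
\begin{equation}\label{eq:far}
 1-P=\frac2{\pi^2}\,(3d+8-6\log2)\,e^{-d}+O(d\,e^{-3d}),\qquad d\to\infty .
\end{equation}

The classical exact formulas for planar critical models, such as those of
Cardy and Schramm, solve linear differential equations in a cross-ratio. One
may therefore ask whether \eqref{eq:main} can be summed in a similar form. Our
second result says that it cannot.

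\begin{theorem}\label{thm:nonhol}
As a function of $k\in(0,1)$, $P$ satisfies no nontrivial linear differential
equation with coefficients in $\C[k]$.
\end{theorem}

The solutions of such equations are closed under sums, products, integration
and algebraic substitution. So the choice of $k$ as the variable does not
matter, and $P$ is not a finite sum of products of algebraic functions,
logarithms and hypergeometric functions with algebraic arguments.

Both theorems are proved in Section~\ref{sec:limit}. They come from an exact
lattice identity, which is best compared with Fomin's. Let $q(a,b)$ be the
probability that the branches from $z$ and $w$ end with the distinct boundary
edges $a$ and $b$, respectively, and let $H$ be the discrete Poisson kernel.
Fomin's identity gives
\begin{equation}\label{eq:fomin}
 q(a,b)-q(b,a)=H(z,a)H(w,b)-H(z,b)H(w,a).
\end{equation}
If $z$ and $w$ are on the boundary, planarity makes one of the two terms on
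the left vanish. If they are in the interior, the branches can wind around
each other any number of times, and each half turn changes the sign. We cancel
this sign by placing matrix weights on the edges that cross two branch cuts,
or zippers. This expresses $q(a,b)+q(b,a)$ as a single Pfaffian
(Theorem~\ref{thm:pf}). Together with \eqref{eq:fomin}, it determines the
joint law of the two exit points.

The method has several sources. Zippers were used for LERW by Kenyon
\cite{Ken1}. Lawler \cite{Law} and Bene\v{s}, Lawler and Viklund \cite{BLV}
combined a zipper of negative weights with Fomin's identity to remove an
unwanted sign from the probability of visiting an edge. Matrix weights in
$SL_2$ are due to Kenyon \cite{Ken2}. Kenyon and Wilson \cite{KW2} developed
them into a general approach to connection probabilities on surfaces, with
explicit formulas when all marked vertices but one lie on a common face.
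Dub\'edat \cite{Dub} used unipotent monodromies for double dimers. What we add
is a particular connection, generating the level two congruence group up to
sign, that gives all the winding classes the same weight. We then evaluate its
scaling limit.

Earlier exact scaling limits for connections in the UST include those for
boundary points \cite{KL,KW1,KKP} and for the branch point of three boundary
points \cite{DLW}. The case of branches that start near a single interior
point, which corresponds to $d\to0$, is studied in \cite{BLLP}. Bulk two-point
functions of loop models in the disk were recently proposed in \cite{DJNS} and
studied for conformal loop ensembles in \cite{JSW}. The connectivities there
are those of clusters. A spanning tree has only one cluster, and $P$ is a
different observable.

\section{Two branches of the wired tree}\label{sec:discrete}

Consider a finite connected graph without self-loops, drawn in a closed disk,
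with conductances $c_e>0$. Let $V$ be its set of interior vertices. Each
\emph{boundary edge} $a$ joins a vertex $x_a\in V$ to its own point on the
circle, which we also call $a$. The points on the circle are wired into a
root, and a spanning tree is sampled with probability proportional to the
product of its conductances. Let $\Delta$ be the Dirichlet Laplacian on $V$,
let $G=\Delta^{-1}$, and let $H(x,a)=c_aG(x,x_a)$.

Fix distinct $z,w\in V$ and define $q(a,b)$ as in the introduction. The
branches from $z$ and $w$ are disjoint exactly when their last edges differ.
By Wilson's algorithm,
\begin{equation}\label{eq:wilson}
 \Prob\{\text{the branches are disjoint}\}=\sum_{a\ne b}q(a,b),
 \qquad q(a,b)\le H(z,a)H(w,b).
\end{equation}

We need some notation.
\begin{itemize}
\item The \emph{zippers} $\gamma_z,\gamma_w$ are disjoint simple arcs from the
circle to $z$ and to $w$, meeting no other vertex. We assume that they cross
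no boundary edge and that every other edge is crossed at most once in total.
This can be arranged by subdividing edges. The starting point of a zipper is
its \emph{foot}.

\item Points of the circle are ordered clockwise from the foot of $\gamma_z$.
Those before the foot of $\gamma_w$ form the \emph{upper arc}, and the others
form the \emph{lower arc}. One should picture $\gamma_z$ coming from the left
and $\gamma_w$ from the right. Each zipper then has an upper and a lower side.
The endpoints of a crossed edge $e$ are denoted $e^+$ and $e^-$ accordingly.

\item To each $x\in V$ we attach anticommuting variables $\theta_x,\tb_x$. Let
$\int$ extract the coefficient of $\prod_x\theta_x\tb_x$, and set
\[
 \av{F}=\frac1{\det\Delta}\int F\,
 \exp\Big(\sum_{x,y}\theta_x\Delta_{xy}\tb_y\Big).
\]
This is the usual fermionic representation of spanning trees; see
\cite{CJSSS}. Wick's rule states that
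$\av{\theta_{x_1}\tb_{y_1}\cdots\theta_{x_n}\tb_{y_n}}=\det[G(x_i,y_j)]$.
Monomials with unequal numbers of $\theta$'s and $\tb$'s have expectation zero.

\item For a boundary edge $a$, let $\psi_a=c_a(\theta_{x_a}\pm\tb_{x_a})$, with
$+$ on the upper arc and $-$ on the lower arc. Finally, let
\[
 \act=-2\sum_{e\text{ crosses }\gamma_z}c_e\,\theta_{e^-}\theta_{e^+}
      +2\sum_{e\text{ crosses }\gamma_w}c_e\,\tb_{e^-}\tb_{e^+}.
\]
\end{itemize}

\begin{theorem}\label{thm:pf}
For boundary edges $a<b$,
\[
 q(a,b)+q(b,a)=\av{\theta_z\,\tb_w\,\psi_a\,\psi_b\;e^{\act}}.
\]
\end{theorem}

The right side is a Gaussian integral with four linear factors. It is
therefore a Pfaffian of order $2|V|+4$, divided by $\det\Delta$.

The proof uses a topological lemma. Let
\[
 L_z=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad
 L_w=\begin{pmatrix}1&2\\0&1\end{pmatrix}.
\]
To a path $\eta$ we associate a product $U(\eta)$, written from left to right.
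It has a factor $L_z$ or $L_w$ for each upward crossing of the corresponding
zipper, and the inverse factor for each downward crossing. It depends only on
the homotopy class of $\eta$ in the disk punctured at $z$ and $w$. Define row
vectors $\ell_z=(1,0)$ and $\ell_w=(0,1)$. Let $u_a=(1,1)$ on the upper arc
and $u_a=(1,-1)$ on the lower arc. Then
\begin{equation}\label{eq:flat}
 \ell_zL_z=\ell_z,\quad \ell_wL_w=\ell_w,\quad
 (1,-1)L_w=(1,1),\quad (1,-1)L_z=-(1,1).
\end{equation}

\begin{lemma}\label{lem:top}
\textup{(i)} If $\eta$ is a simple arc from $a$ to $b$ that avoids $z$ and $w$
and does not separate them, then $\det(u_aU(\eta),u_b)=0$.

\textup{(ii)} If $\eta_z,\eta_w$ are disjoint simple arcs from $z$ to $a$ and
from $w$ to $b$, then
\[
 \det(\ell_zU(\eta_z),u_a)\,\det(\ell_wU(\eta_w),u_b)=
 \begin{cases}-1,&a<b,\\ +1,&b<a.\end{cases}
\]
\end{lemma}

\begin{proof}
By \eqref{eq:flat}, transport along the circle carries $u$ to itself, except
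for a change of sign at the foot of $\gamma_z$. The arc in (i) is homotopic to
an arc of the circle, so $u_aU(\eta)=\pm u_b$.

For (ii), the first two relations in \eqref{eq:flat} show that the left side
does not depend on how the arcs wind around their own starting points. Deform
the pair of arcs by an isotopy that fixes $z$ and $w$ and lets $a$ and $b$
slide along the circle. Since $\det L_z=\det L_w=1$, the left side changes
only when $a$ or $b$ passes the foot of $\gamma_z$, and then it changes sign.
The same holds for the right side.

Any two pairs of arcs are related by such an isotopy. Indeed, they are related
by an orientation-preserving homeomorphism of the disk fixing $z$ and $w$, and
the pure mapping class group of the thrice-punctured sphere is trivial
\cite[Proposition~2.3]{FM}. It thus suffices to check one pair. If both arcs
go to the upper arc without crossing a zipper, then $a<b$ and the product is
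$\det((1,0),(1,1))\det((0,1),(1,1))=-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pf}]
Let $\Psi_x$ be the column vector with entries $\theta_x,\tb_x$, and write
$[\Psi,\Phi]=\Psi_1\Phi_2-\Psi_2\Phi_1$. For an edge $e=xy$ inside $V$, let
$U_{xy}$ be the matrix of the step from $x$ to $y$. Because $\det U_{xy}=1$,
the expression $[\Psi_x,U_{xy}\Psi_y]$ does not depend on the orientation of
$e$. The definition of $\act$ gives
\begin{equation}\label{eq:product}
 e^{\act+\sum\theta_x\Delta_{xy}\tb_y}
 =\prod_x\big(1+\Delta_{xx}\theta_x\tb_x\big)
  \prod_{e=xy}\exp\big(-c_e[\Psi_x,U_{xy}\Psi_y]\big).
\end{equation}
Each edge factor has three terms: $1$, the bilinear term, and a multiple of
$\theta_x\tb_x\theta_y\tb_y$.

Multiply \eqref{eq:product} by $\theta_z\tb_w\psi_a\psi_b$ and expand. A term
contributes to the integral only if it has exactly two variables at every
vertex. The edges where the bilinear term is chosen then form cycles, together
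with two vertex-disjoint self-avoiding paths that pair up the four inserted
factors. Paths of length zero are allowed. Fix the two paths, and let $V'$ be
the set of vertices on neither. The sum over all remaining choices is the
integral over $V'$ of the factors in \eqref{eq:product} that involve only
$V'$.

For row vectors $\ell,\ell'$ we have
\[
 (\ell\Psi_x)\big(-[\Psi_x,U_{xy}\Psi_y]\big)=\theta_x\tb_x\,\ell U_{xy}\Psi_y,
 \qquad
 (\ell\Psi_x)(\ell'\Psi_x)=\theta_x\tb_x\det(\ell,\ell').
\]
Hence a path $\eta$ from $x$ to $y$ that pairs the factor $\ell\Psi_x$ with a
later factor $\ell'\Psi_y$ contributes $\det(\ell U(\eta),\ell')$ times the
product of its conductances. In our case $\theta_z=\ell_z\Psi_z$,
$\tb_w=\ell_w\Psi_w$ and $\psi_a=c_au_a\Psi_{x_a}$.

Suppose first that $z$ is paired with $w$. The path from $a$ to $b$ cannot
separate $z$ from $w$, so the contribution vanishes by
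Lemma~\ref{lem:top}(i). For the other two pairings, note that
\[
 \theta_z\tb_w\psi_a\psi_b=-(\theta_z\psi_a)(\tb_w\psi_b)
 =(\theta_z\psi_b)(\tb_w\psi_a).
\]
By Lemma~\ref{lem:top}(ii), the two paths contribute in both cases the product
$c(\eta_z)c(\eta_w)$ of their conductances, boundary edges included, with a
plus sign.

The disk slit along $\eta_z$ and $\eta_w$ is simply connected and does not
contain the punctures. So on $V'$ we can write $U_{xy}=g_x^{-1}g_y$ with
$g_x\in SL_2(\R)$. The substitution $\Psi_x\mapsto g_x^{-1}\Psi_x$ preserves
$\theta_x\tb_x$ and removes the matrices. The integral over $V'$ is therefore
the principal minor $\det\Delta_{V'}$. By the matrix-tree theorem,
\[
 c(\eta_z)\,c(\eta_w)\,\frac{\det\Delta_{V'}}{\det\Delta}
\]
is the probability that $\eta_z$ and $\eta_w$ are the branches from $z$ and
$w$. Summing over the paths gives the theorem.
\end{proof}

\section{Two branches of the wired tree: The scaling limit}\label{sec:limit}

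We first pass to the limit in Theorem~\ref{thm:pf}. The useful feature of
$\act$ is that one zipper carries only $\theta$'s and the other only $\tb$'s.
Wick's rule therefore never pairs two points of the same zipper, and the
singularity of the Green's function plays no role. We then integrate over the
two exit points. This requires some explicit integrals, collected in
Proposition~\ref{prop:integrals} and proved in the Appendix.

\subsection{Zippers in the strip}

\begin{lemma}\label{lem:exists}
The limit $P=\lim_{\delta\to0}P_\delta$ exists and depends only on $d$.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.1]{LSW}, $LE(S^1)$ converges in law, uniformly up to
reparametrization, to a radial SLE$_2$ curve $\eta$ between $z$ and a boundary
point sampled from harmonic measure. Couple the paths so that they converge
almost surely. Given $LE(S^1)$, the probability of non-intersection is the
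discrete harmonic measure of $\p D$ in $D\setminus LE(S^1)$, seen from the
starting point of $S^2$. By the invariance principle and the discrete and
continuous Beurling estimates (see \cite{LL}), this converges to the harmonic
measure of $\p D$ from $w$ in $D\setminus\eta$. Here we use that $\eta$ meets
$\p D$ in a single point, which is polar. The expectation of the limit is a
conformal invariant of $(D,z,w)$, hence a function of $d$.
\end{proof}

We will compute $P$ in the strip $\{|\mathrm{Im}\,\zeta|<\pi/2\}$, with the
following notation.
\begin{itemize}
\item The marked points are $z=-d/2$ and $w=d/2$. The zippers are
$I=(-\infty,z]$ and $J=[w,\infty)$. The upper boundary line is ordered from
left to right. It is followed by the lower line, ordered from right to left.

\item The Green's function, normalized by $-\nabla^2G(\cdot,\zeta)=\delta_\zeta$,
is
\begin{equation}\label{eq:green}
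 G(x+iy,x'+iy')=\frac1\pi\sum_{n\ge1}\frac{e^{-n|x-x'|}}n
 \sin n\big(y+\tfrac\pi2\big)\,\sin n\big(y'+\tfrac\pi2\big).
\end{equation}

\item We use anticommuting symbols $\theta(\zeta),\tb(\zeta)$ and their
derivatives. Their expectations are defined by Wick's rule and
$\av{\theta(\zeta)\tb(\zeta')}=G(\zeta,\zeta')$. A prime on $\theta$ or $\tb$
denotes the vertical derivative. We write $\theta_\pm(s),\tb_\pm(s)$ for the
inward normal derivatives at $s\pm i\pi/2$.

\item At the boundary point $a=s\pm i\pi/2$ we set
$\psi(a)=\psi_\pm(s)=\theta_\pm(s)\pm\tb_\pm(s)$. We also set
\begin{gather*}
 \act=-2\int_I\theta\theta'\,dx+2\int_J\tb\tb'\,dx,\\
 p(a,b)=\av{\theta(z)\tb(w)\psi(a)\psi(b)e^{\act}}.
\end{gather*}
The last expression means the series obtained by expanding the exponential and
applying Wick's rule under the integrals.
\end{itemize}

\begin{proposition}\label{prop:density}
For boundary points $a<b$, the series $p(a,b)$ converges absolutely and is
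nonnegative. Moreover,
\[
 P=\iint_{a<b}p(a,b)\,|da|\,|db|.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:exists} we may take $D=(-1,1)^2$, $z=0$, $w\in(0,1)$ and
$1/\delta\in\Z$, with unit conductances. Every value of $d$ arises in this
way. Let the zippers run along the line $\mathrm{Im}\,\zeta=-\delta/2$. Thus
$\gamma_z$ crosses the edges $\{x-i\delta,x\}$ with $x\le z$, and $\gamma_w$
crosses those with $x\ge w_\delta$, where $w_\delta$ is the starting point of
$S^2$.

The discrete Green's function of the square converges to the continuous one,
together with all its difference quotients in both variables. The convergence
is uniform over pairs of points in the closed square at distance at least
$\varepsilon$ from each other. (After odd reflection in the sides, this is the
interior convergence of discrete harmonic functions \cite{CFL}.)

Let $a,b$ tend to distinct boundary points other than the corners and the
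feet. In Theorem~\ref{thm:pf}, write
$\theta_{e^-}\theta_{e^+}=\theta_{e^-}(\theta_{e^+}-\theta_{e^-})$, do the same
for $\tb$, and expand $e^{\act}$. Consider a term with $j$ edges from
$\gamma_z$ and $l$ edges from $\gamma_w$. It vanishes unless $|j-l|\le1$.
Otherwise it equals $\delta^{j+l+2}\,2^{j+l}/(j!\,l!)$ times a signed sum of at
most two determinants of order at most $2j+3$.

Each entry of these determinants is a value or a difference quotient of $G$.
It pairs two different objects among $\gamma_z,\gamma_w,a,b$, where $z$ and
$w_\delta$ count as parts of their zippers. So the entries are uniformly
bounded, and they converge uniformly. There are $O(1/\delta)$ choices for each
edge. By Hadamard's inequality, the terms with a given $j$ contribute at most
$\delta^2C^{j+1}j^j/(j!)^2$ in absolute value, which is summable in $j$. It
follows that $\delta^{-2}(q(a,b)+q(b,a))$ converges to the analogue of
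$p(a,b)$ for the square.

In the square, $H(z,a)$ and $H(w_\delta,a)$ are $O(\delta)$ uniformly in $a$.
Hence \eqref{eq:wilson} and bounded convergence give the integral formula
there. Finally, map the square conformally onto the strip, respecting complex
conjugation and the marked points. The Green's function is invariant, and so
is a normal derivative multiplied by arc length. Thus $p(a,b)|da||db|$ is
invariant term by term.
\end{proof}

Next we write the integral in terms of a Fredholm determinant. Put
\[
 X_t=\tfrac12\big(\psi_+(t)+\psi_-(t)\big),\qquad
 Y_s=\tfrac12\big(\psi_+(s)-\psi_-(s)\big).
\]
For $s<t$ there are four ordered pairs $a<b$ whose real parts are $s$ and $t$.
The sum of $\psi(a)\psi(b)$ over these pairs is
\[
 \psi_+(s)\psi_+(t)+\psi_-(t)\psi_-(s)+\psi_+(s)\psi_-(t)+\psi_+(t)\psi_-(s)
 =-4X_tY_s.
\]
Therefore
\begin{equation}\label{eq:XY}
 P=-4\iint_{s<t}\av{\theta(z)\tb(w)X_tY_s\,e^{\act}}\,ds\,dt.
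\end{equation}

Let $\Omega=I\sqcup J\sqcup\{*\}$. Give it the signed measure $\omega$ that
equals $-2\,dx$ on $I\cup J$ and has mass $\tau$ at the extra point $*$. Define
\[
 (\alpha,\beta)=(\theta,\theta')\text{ on }I,\qquad
 (\alpha,\beta)=(\tb',\tb)\text{ on }J,\qquad
 (\alpha,\beta)=(\theta(z),\tb(w))\text{ at }*.
\]
Then $\act+\tau\theta(z)\tb(w)=\int\alpha\beta\,d\omega$. By reflection
symmetry in the real axis, any two symbols among the $\alpha$'s and $X$'s have
zero covariance. The same is true of the $\beta$'s and $Y$'s.

We list the remaining covariances. Let $r(x)=|x|-d/2$. For odd $n$ set
\[
 \lambda_n=\frac{k^n}{\pi n},\qquad
 \varphi_n=e^{-nr}\mathbf 1_I,\qquad \chi_n=e^{-nr}\mathbf 1_J,
\]
and for even $n$ set
\[
 \lambda_n=-\frac{nk^n}{\pi},\qquad
 \varphi_n=e^{-nr}\mathbf 1_J,\qquad \chi_n=e^{-nr}\mathbf 1_I.
\]
By \eqref{eq:green},
\begin{equation}\label{eq:K}
 K(x,y):=\av{\alpha(x)\beta(y)}=\sum_{n\ge1}\lambda_n\varphi_n(x)\chi_n(y).
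\end{equation}
The point $*$ is to be read as $z\in I$ in the first argument of a kernel and
in the functions $\varphi_n$ and $\mu_s$. It is to be read as $w\in J$ in the
second argument and in $\chi_n$ and $\nu_t$. Here $\mu_s,\nu_t$ are defined
just below.

The Poisson kernel of the strip at $s+i\pi/2$ is
$\cos y/(2\pi(\cosh(x-s)-\sin y))$. With
\[
 f(x)=\frac1{2\pi\cosh x},\qquad g(x)=\frac1{2\pi\cosh^2x},
\]
it gives
\begin{align*}
 \mu_s(x)&:=\av{\alpha(x)Y_s}=f(x-s)\mathbf 1_I(x)-g(x-s)\mathbf 1_J(x),\\
 \nu_t(y)&:=\av{X_t\beta(y)}=-g(y-t)\mathbf 1_I(y)+f(y-t)\mathbf 1_J(y).
\end{align*}
In $\av{X_tY_s}$ the pairings between points of the same boundary line cancel.
What remains is the Poisson kernel between opposite lines,
\[
 \av{X_tY_s}=\frac1{4\pi\cosh^2((t-s)/2)}=2(f*g)(t-s).
\]

Regard $K$ as an integral operator with respect to $\omega$, and let
$Z=\det(1+K)$. We will see in Lemma~\ref{lem:det} that $Z\ge1$ at $\tau=0$. So
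for small $\tau$ the resolvent $R=K(1+K)^{-1}$ exists, and \eqref{eq:K} gives
$|R(y,x)|\le Ce^{-r(x)-r(y)}$. Wick's rule turns the next expectation into the
Fredholm series of a first minor, so
\begin{multline}\label{eq:minor}
 \av{X_tY_s\,e^{\int\alpha\beta\,d\omega}}
 =Z\Big(\av{X_tY_s}-\int\mu_s\nu_t\,d\omega\\
 +\iint R(y,x)\mu_s(x)\nu_t(y)\,d\omega(x)\,d\omega(y)\Big).
\end{multline}
The left side is affine in $\tau$. Its coefficient of $\tau$ is the integrand
in \eqref{eq:XY}.

To integrate \eqref{eq:minor} over $s<t$, define
\begin{align*}
 c_0&=-8\iint_{s<t}\Big((f*g)(t-s)+\int_{I\cup J}\mu_s\nu_t\,dx\Big)\,ds\,dt,\\
 K_1(x,y)&=4\iint_{s<t}\mu_s(x)\nu_t(y)\,ds\,dt.
\end{align*}
For a bounded kernel $\Xi$, let
\[
 \lin(\Xi)=Z\Big(\tau\,\Xi(z,w)
 -\iint R(y,x)\,\Xi(x,y)\,d\omega(x)\,d\omega(y)\Big).
\]
Finally, let $K_\sigma$ be obtained from \eqref{eq:K} by replacing $n$ with
$n+\sigma$ in the formulas for $\lambda_n,\varphi_n,\chi_n$, keeping the odd
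and even cases as they are. Let $\dot K=\p_\sigma K_\sigma|_{\sigma=0}$.

\begin{proposition}\label{prop:integrals}
The integral defining $c_0$ converges absolutely, and
\[
 c_0=-\frac4\pi\Big(\frac d2+1-\log2\Big),\qquad
 K_1=\mathbf 1_{I\times J}+\frac4\pi\dot K+\Phi,
\]
where
\[
 \Phi(x,y)=-\frac2\pi\,\frac{\mathbf 1_{I\times I}(x,y)+\mathbf 1_{J\times J}(x,y)}
 {1+e^{x-y}}.
\]
\end{proposition}

Since $f$ and $g$ are integrable and $R$ decays exponentially, Fubini's
theorem applies to the last term of \eqref{eq:minor}. Write $[\tau]$ for the
coefficient of $\tau$. From \eqref{eq:XY}, \eqref{eq:minor} and
Proposition~\ref{prop:integrals} we obtain
\begin{equation}\label{eq:four}
 P=[\tau]\Big(c_0Z+\lin(\mathbf 1_{I\times J})+\frac4\pi\lin(\dot K)+\lin(\Phi)\Big).
\end{equation}

\subsection{Determinant expansions}

We now evaluate the four terms of \eqref{eq:four}. Let
\[
 t(M,N)=4^{|N|}\,C(M,N)^2\prod_{j\in M\cup N}|\lambda_j|.
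\]
Inserting the values of $\lambda_j$ gives
\begin{equation}\label{eq:tT}
 \frac4\pi\,t(M,N)=\frac{\Pi N}{\Pi M}\,T(M,N)\qquad\text{if }|M|=|N|+1.
\end{equation}

\begin{lemma}\label{lem:det}
We have
\[
 Z=\sum_{|M|=|N|}t(M,N)+\tau\sum_{|M|=|N|+1}t(M,N).
\]
\end{lemma}

\begin{proof}
Let $A_{ij}=\int\chi_i\varphi_j\,d\omega$. Then $A_{ij}=\tau$ if $i,j$ are both
odd, $A_{ij}=0$ if both are even, and $A_{ij}=-2/(i+j)$ otherwise. With
$\lambda=\mathrm{diag}(\lambda_n)$ we have $Z=\det(1+\lambda A)$, which we
expand in principal minors.

The minor of $A$ on $M\cup N$ is the determinant of
\[
 \begin{pmatrix}\tau\mathbf 1\mathbf 1^{\top}&-2Q\\-2Q^{\top}&0\end{pmatrix},
 \qquad Q=\Big[\frac1{m+n}\Big]_{m\in M,\,n\in N}.
\]
It equals $(-4)^{|N|}(\det Q)^2$ if $|M|=|N|$. It equals
$\tau(-4)^{|N|}\det[Q\,|\,\mathbf 1]^2$ if $|M|=|N|+1$, and it is zero in all
other cases. By Cauchy's formula, $|\det Q|=C(M,N)$ in the first case. Sending
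one element of $N$ to infinity in that formula gives
$|\det[Q\,|\,\mathbf 1]|=C(M,N)$ in the second. The sign $(-1)^{|N|}$ cancels
against the signs of the $\lambda_n$ with $n$ even.
\end{proof}

The columns of $Q$ have Euclidean norm less than $1$. Hadamard's inequality
therefore gives $C(M,N)^2\le|M|+1$. Since $\sum_nnk^n<\infty$, the series in
Lemma~\ref{lem:det} and in \eqref{eq:main} converge absolutely.

The proof of the lemma and this bound did not use that the exponents are
integers. Both remain valid for $K_\sigma$ with $|\sigma|$ small, and also
when a term of odd type with a small positive exponent is added to $K$. This
justifies the termwise operations in the next proof.

\begin{lemma}\label{lem:three}
Set $b_j=h_j-\log2$ for odd $j$ and $b_j=h_j-\log2+1/j$ for even $j$. Then
\begin{align}
 [\tau]\lin(\mathbf 1_{I\times J})
 &=\sum_{|M|=|N|}\frac{\Pi M}{\Pi N}\,T(M,N),\label{eq:one}\\
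 [\tau]\lin(\dot K)
 &=-\sum_{|M|=|N|+1}t(M,N)\Big((|M|+|N|)\,d\notag\\
 &\hspace{5em}+\sum_{m\in M}\frac1m-\sum_{n\in N}\frac1n
   +\sum_{m\in M,\,n\in N}\frac4{m+n}\Big),\label{eq:two}\\
 [\tau]\lin(\Phi)
 &=-\frac8\pi\sum_{|M|=|N|+1}t(M,N)\sum_{j\in M\cup N}b_j.\label{eq:three}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $\Xi$ is trace class and vanishes on $I\times I$ and $J\times J$.
Then $\tr\Xi=\tau\,\Xi(z,w)$, and hence
\begin{equation}\label{eq:deriv}
 \lin(\Xi)=Z\tr\big((1-R)\Xi\big)
 =\p_\varepsilon\det(1+K+\varepsilon\Xi)\big|_{\varepsilon=0}.
\end{equation}
In particular, $\lin(\dot K)=\p_\sigma\det(1+K_\sigma)|_{\sigma=0}$. Shifting
every element of $M\cup N$ by $\sigma$ leaves the numerator of $C(M,N)$
unchanged. Logarithmic differentiation of the other factors of $t(M,N)$ gives
\eqref{eq:two}.

Next, apply \eqref{eq:deriv} to
$\Xi(x,y)=e^{-\kappa r(x)-\kappa r(y)}\mathbf 1_{I\times J}(x,y)$ with
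$\kappa>0$. This is a term of odd type with exponent $\kappa$, so
\[
 [\tau]\lin(\Xi)=\sum_{|M|=|N|}4^{|N|}\,C(M\cup\{\kappa\},N)^2
 \prod_{j\in M\cup N}|\lambda_j|.
\]
Let $\kappa\downarrow0$, using dominated convergence on both sides. Since
$C(M\cup\{0\},N)=C(M,N)\,\Pi M/\Pi N$, we get \eqref{eq:one}.

It remains to treat $\Phi$, for which $\Phi(z,w)=0$. Let
\[
 B_{ij}=\iint\chi_i(x)\,\Phi(x,y)\,\varphi_j(y)\,d\omega(x)\,d\omega(y).
\]
By \eqref{eq:K},
\[
 \lin(\Phi)=-Z\tr\big((1+\lambda A)^{-1}\lambda B\big)
 =\p_\varepsilon\det\big(1+\lambda(A-\varepsilon B)\big)\big|_{\varepsilon=0}.
\]
We claim that
\begin{equation}\label{eq:B}
 B_{ij}=\frac4\pi\,(b_i+b_j)\,A_{ij}.
\end{equation}
For odd $m$ and even $n$, expanding in geometric series gives
\[
 b_m=\int_0^\infty\frac{e^{-mu}}{1+e^{u}}\,du,\qquad
 b_n=\int_0^\infty\frac{e^{-nu}}{1+e^{-u}}\,du.
\]
Splitting the quadrant along its diagonal, we find
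\[
 B_{mn}=B_{nm}
 =-\frac8\pi\int_0^\infty\!\!\int_0^\infty\frac{e^{-mu-nv}}{1+e^{u-v}}\,du\,dv
 =-\frac8\pi\,\frac{b_m+b_n}{m+n}.
\]
If $i,j$ are both odd, only the pairs $x=*$, $y\in I$ and $x\in J$, $y=*$
contribute to $B_{ij}$. They give $4\tau b_j/\pi$ and $4\tau b_i/\pi$,
respectively. If $i,j$ are both even, then $B_{ij}=0$. This proves
\eqref{eq:B}.

To first order in $\varepsilon$, the matrix $A-\varepsilon B$ is thus obtained
from $A$ by multiplying the $j$th row and the $j$th column by
$1-4\varepsilon b_j/\pi$, for every $j$. The expansion in principal minors
gives \eqref{eq:three}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:nonhol} and an example}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The limit exists by Lemma~\ref{lem:exists} and is given by \eqref{eq:four}.
The term \eqref{eq:one} is the first series in \eqref{eq:main}. The other
three terms of \eqref{eq:four} are sums over $|M|=|N|+1$. By
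Proposition~\ref{prop:integrals} and Lemmas~\ref{lem:det} and~\ref{lem:three},
the total coefficient of $-\frac4\pi t(M,N)$ in them is
\[
 \frac d2+1-\log2+(|M|+|N|)\,d+\sum_{m}\Big(2b_m+\frac1m\Big)
 +\sum_{n}\Big(2b_n-\frac1n\Big)+\sum_{m,n}\frac4{m+n},
\]
where $m$ runs over $M$ and $n$ over $N$. Each $j\in M\cup N$, odd or even,
contributes $1/j+2h_j-2\log2$ to the two middle sums. So the coefficient is
$\Lambda(M,N)$, and \eqref{eq:tT} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonhol}]
Let $\xi=4/\pi^2$, which is transcendental. By \eqref{eq:main} we can write
$P=P_0(k)+P_1(k)\log k$, where $P_0$ and $P_1$ are analytic in the unit disk
and
\[
 P_1=\sum_{|M|=|N|+1}\Big(2|M|-\frac12\Big)\frac{\Pi N}{\Pi M}\,C(M,N)^2\,
 \xi^{|M|}\,k^{\Sigma M+\Sigma N}.
\]
Thus $P_1=\sum a_{j,n}\xi^jk^n$ with rational $a_{j,n}\ge0$. If $|M|=j$, the
smallest possible value of $\Sigma M+\Sigma N$ is $n_j=j(2j-1)$, attained when
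$M\cup N=\{1,\dots,2j-1\}$. Hence, for $j\ge1$,
\begin{equation}\label{eq:support}
 a_{j,n}=0\ \text{ for }n<n_j,\qquad a_{j,n_j}>0.
\end{equation}

Suppose that a nonzero linear differential operator with polynomial
coefficients annihilates $P$. Since $\log k$ is not meromorphic at $0$, the
operator also annihilates $P_1$. This condition is a homogeneous linear system
over $\Q(\xi)$ in the finitely many coefficients of the operator. The system
has a nonzero solution over $\C$, so it has one over $\Q(\xi)$. After clearing
denominators and multiplying by a power of $k$, we obtain a nonzero finite sum
\[
 \mathcal D=\sum_{i,l\ge0}\xi^ik^l\,Q_{i,l}\Big(k\frac{\p}{\p k}\Big),
\]
where the $Q_{i,l}$ are polynomials over $\Q$, such that $\mathcal DP_1=0$. By
transcendence, this identity also holds with $\xi$ treated as an
indeterminate.

Among the pairs $(i,l)$ with $Q_{i,l}\ne0$, choose $(i_0,l_0)$ by first
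maximizing $i$ and then minimizing $l$. Fix a large $j$, and give the monomial
$\xi^{i}k^{n}$ the weight $n-(4j-1)i$. Then $(i_0,l_0)$ is the unique term of
least weight in $\mathcal D$. Moreover,
\[
 n_i-(4j-1)i=2(i-j)^2-2j^2,
\]
so by \eqref{eq:support} the unique term of least weight in $P_1$ is
$\xi^jk^{n_j}$. The coefficient of $\xi^{i_0+j}k^{l_0+n_j}$ in
$\mathcal DP_1$ is therefore $a_{j,n_j}Q_{i_0,l_0}(n_j)$. It follows that
$Q_{i_0,l_0}(n_j)=0$ for all large $j$, which is impossible for a nonzero
polynomial.
\end{proof}

\medskip\noindent\textbf{Example.}
The pairs $(M,N)$ with $\Sigma M+\Sigma N\le4$ that occur in \eqref{eq:main}
are $(\emptyset,\emptyset)$, $(\{1\},\emptyset)$, $(\{3\},\emptyset)$ and
$(\{1\},\{2\})$. With $d'=d-2\log2$ they give
\[
 1-P=\frac2{\pi^2}\Big[(3d'+8)\,e^{-d}+\Big(d'+\frac{17}9\Big)e^{-3d}\Big]
 +O(d\,e^{-5d}),
\]
which refines \eqref{eq:far}.

The series can also be compared numerically with the known exponent $3/4$.
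Take the points $\pm\rho$ in the unit disk, so that $\rho=\tanh(d/4)$. For
$k=e^{-2},\,0.5,\,0.7$, summing \eqref{eq:main} gives
$P\approx0.729,\,0.365,\,0.224$, and hence
$P/\rho^{3/4}\approx1.30,\,1.37,\,1.38$. This is only a consistency check. We
do not determine the limit of the ratio as $\rho\to0$.

\section*{Appendix: Proof of Proposition~\ref{prop:integrals}}

The functions $f$ and $g$ are even, with $\int f=1/2$ and $\int g=1/\pi$. The
substitution $x\mapsto e^{x}$ makes the integrands in their convolutions
rational, and one finds
\[
 (f*g)(u)=\frac1{8\pi\cosh^2(u/2)},
\]
and, for $u>0$,
\begin{align*}
 (f*f)(u)&=\frac u{2\pi^2\sinh u}=\frac1{\pi^2}\sum_{n\text{ odd}}u\,e^{-nu},\\
 (g*g)(u)&=\frac{u\coth u-1}{\pi^2\sinh^2u}
 =\frac1{\pi^2}\sum_{n\text{ even}}(n^2u-2n)\,e^{-nu}.
\end{align*}

We begin with $K_1$. If $f_1,f_2$ are even and integrable, then
\[
 \iint_{s<t}f_1(x-s)f_2(y-t)\,ds\,dt=\int_{-\infty}^{y-x}(f_1*f_2)(u)\,du.
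\]
On $I\times I$ and on $J\times J$ this gives
\[
 K_1(x,y)=-4\int_{-\infty}^{y-x}f*g=-\frac2\pi\,\frac1{1+e^{x-y}}=\Phi(x,y).
\]
In the other two cases write $v=|x-y|=d+r(x)+r(y)$. On $I\times J$,
\begin{align*}
 K_1=1-4\int_v^\infty f*f
 &=1-\frac4{\pi^2}\sum_{n\text{ odd}}\Big(\frac vn+\frac1{n^2}\Big)e^{-nv}\\
 &=1+\frac4\pi\,\p_\sigma\Big|_{\sigma=0}
   \sum_{n\text{ odd}}\frac{e^{-(n+\sigma)v}}{\pi(n+\sigma)}.
\end{align*}
On $J\times I$,
\begin{align*}
 K_1=4\int_v^\infty g*g
 &=\frac4{\pi^2}\sum_{n\text{ even}}(nv-1)\,e^{-nv}\\
 &=\frac4\pi\,\p_\sigma\Big|_{\sigma=0}
   \sum_{n\text{ even}}\Big(-\frac{n+\sigma}\pi\Big)e^{-(n+\sigma)v}.
\end{align*}
The two sums being differentiated are the two blocks of $K_\sigma$. This
proves the formula for $K_1$.

We turn to $c_0$. Let $h=t-s>0$. The integrand in its definition is
\[
 \int_{-d/2}^\infty f(x-s)g(x-t)\,dx-\int_{d/2}^\infty g(x-s)f(x-t)\,dx.
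\]
Substituting $u=x-s$ in the first integral and $u=t-x$ in the second, this
becomes
\[
 \int_\R f(u)\,g(u-h)\,
 \Big(\mathbf 1\{s>-\tfrac d2-u\}-\mathbf 1\{s>\tfrac d2+u-h\}\Big)\,du.
\]
The integral of the difference of indicators over $s$ is $d+2u-h$, and the
integral of its absolute value is $|d+2u-h|$. This proves absolute
convergence. With $v=u-h$ we get
\[
 c_0=-8\iint_{v<u}(d+u+v)\,f(u)\,g(v)\,du\,dv.
\]
By symmetry, $\iint_{v<u}f(u)g(v)\,du\,dv=1/(4\pi)$. Let
$\gamma(v)=\int_0^v\sech x\,dx$. Discarding odd integrands,
\begin{multline*}
 \iint_{v<u}(u+v)f(u)g(v)\,du\,dv\\
 =\frac1{4\pi^2}\Big(\int_\R u\sech u\tanh u\,du
 -\int_\R v\,\gamma(v)\sech^2v\,dv\Big).
\end{multline*}
The first integral on the right equals $\pi$, by parts. For the second, note
that $v\tanh v-\log\cosh v$ is a primitive of $v\sech^2v$ and tends to $\log2$
at $\pm\infty$. Also,
\[
 \int_\R\sech v\,\log\cosh v\,dv=-\int_{-\pi/2}^{\pi/2}\log\cos\phi\,d\phi
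 =\pi\log2.
\]
Integrating by parts, the second integral equals $\pi\log2-(\pi-\pi\log2)$.
Altogether,
\[
 c_0=-8\Big(\frac d{4\pi}+\frac{1-\log2}{2\pi}\Big)
 =-\frac4\pi\Big(\frac d2+1-\log2\Big),
\]
as claimed. \qed

\end{document}
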